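\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[centering]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\hdim}{\dim_H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\hc}{\mathcal H_\infty}
\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cd}{\mathcal D}
\newcommand{\cw}{\mathcal W}
\newcommand{\scg}{\mathscr G}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[A non-conformal mass transference principle]{A non-conformal mass transference principle and the shrinking target problem on self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

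\begin{abstract}
For conformal expanding maps, the Hausdorff dimension of a shrinking target set is the zero of a pressure function. For self-affine sets, formulas of this kind have been obtained for almost every choice of translations, and for some special families.

We prove a mass transference principle on every strongly separated self-affine set in $\R^d$ with Zariski dense linear parts. It determines the dimension of shrinking target sets for arbitrary cylinder targets, and for Euclidean balls with typical centres, in every dimension. In $\R^2$ and $\R^3$ it does so for arbitrary open targets. All these sets have a large intersection property. The main step is a sharp estimate for the effect of a random matrix product on an arbitrary Frostman measure, proved by observing the measure through Gaussian noise.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Jarn\'ik and Besicovitch, for $\tau\ge2$ the numbers within $q^{-\tau}$ of infinitely many rationals $p/q$ form a set of Hausdorff dimension $2/\tau$. The mass transference principle of Beresnevich and Velani \cite{BV} explains this: when a $\limsup$ set of balls has full measure, shrinking the balls leaves a set whose dimension can be bounded from below.

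The dynamical counterpart is the shrinking target problem of Hill and Velani \cite{HV95}. Given an expanding map $T:K\to K$, a point $y\in K$ and a positive function $f$ with Birkhoff sums $S_nf$, it asks for the dimension of
\[W(y,f)=\{x\in K:|T^nx-y|<e^{-S_nf(x)}\text{ for infinitely many }n\}.\]
For many conformal maps the answer is the root of $P(-s(f+\log|T'|))=0$; see \cite{HV97} and the survey \cite{HHL}. Y.~He \cite{He} derived such formulas from a transference principle. Roughly, if $\limsup B_n$ has full measure for a quasi-self-conformal measure $\nu$, and open subsets $E_n$ of the balls $B_n$ have $s$-dimensional Hausdorff content at least $|B_n|^{\dim\nu}$, then $\limsup E_n$ lies in Falconer's large intersection class \cite{F94} of dimension $s$.

Much less is known without conformality. On self-affine sets, Koivusalo and Ram\'irez \cite{KR}, B\'ar\'any and Troscheit \cite{BT}, and Koivusalo, Liao and Rams \cite{KLR} treated cylinder targets for Lebesgue almost all translations. Euclidean balls were treated on Bedford--McMullen carpets by B\'ar\'any and Rams \cite{BR}, and on Przytycki--Urba\'nski fractals by Jordan and Koivusalo \cite{JK}. The dimension of a given separated self-affine set with Zariski dense linear parts is now known, by work of B\'ar\'any, Hochman and Rapaport \cite{BHR} in $\R^2$, of Rapaport \cite{Rap} and Morris and Sert \cite{MS} in $\R^3$, and of Li, Pan and Zhang \cite{LPZ} in $\R^d$. These theorems rest on stationary measures, and they do not settle the shrinking target problem. The preimage of a target under $T^n$ resembles a stationary measure only down to the diameter of the cylinders of level $n$, whereas the problem is decided at exponentially smaller scales. Our aim is a transference principle that reaches those scales.

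Let $d\ge2$, and let $\phi_i(x)=A_ix+b_i$, $i\in\Lambda$, be finitely many (at least two) invertible affine contractions of $\R^d$ with attractor $K$. Throughout the paper we assume:
\begin{enumerate}
\item[(S)] the sets $\phi_i(K)$ are pairwise disjoint;
\item[(Z)] the Zariski closure of the group generated by the $A_i$ contains $\mathrm{SL}_d(\R)$.
\end{enumerate}
For $d=2$, condition (Z) means strong irreducibility and proximality, as in \cite{BHR}. Define $T=\phi_i^{-1}$ on $\phi_i(K)$. We write $|S|$ for the diameter of $S$ and scale so that $|K|=1$. For a word $w=w_1\cdots w_n$, put $\phi_w=\phi_{w_1}\circ\cdots\circ\phi_{w_n}$, $A_w=A_{w_1}\cdots A_{w_n}$ and $K_w=\phi_w(K)$. The image of a measure $m$ under a map $\phi$ is written $\phi m$. A \emph{self-affine measure of order $q$} is a probability measure $\nu=\sum_{|w|=q}p_w\phi_w\nu$ with all $p_w>0$.

Let $\alpha_1(A)\ge\dots\ge\alpha_d(A)$ be the singular values of $A$. For $0\le s\le d$ and continuous $f:K\to[0,\infty)$, set
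\[s_i=\min\{1,(s-i+1)^+\},\qquad \varphi^s(A)=\prod_{i=1}^d\alpha_i(A)^{s_i},\]
\[P(s,f)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\varphi^s(A_w)\sup_{K_w}e^{-sS_nf},\qquad P(s)=P(s,0).\]
The pressure is continuous and strictly decreasing in $s$. The zero $s_*$ of $P(s)$ is the affinity dimension \cite{F88}, and $s_*<d$ by (S).

The Hausdorff content is $\hc^s(U)=\inf\{\sum|S_j|^s:U\subset\bigcup S_j\}$. We measure targets by a variant of it, in the spirit of Daviaud's essential content \cite{Dav}. Put $[m]_s=\sup_{|S|>0}m(S)/|S|^s$.

\begin{defn}
A finite measure $m$ on $K$ is \emph{tame} if, for some $k\ge0$, the measure $T^km$ is absolutely continuous with respect to an ergodic $T$-invariant probability measure. For $U\subset K$ relatively open, let
\[\cc^s(U)=\sup\{m(U):m\text{ is tame and }[m]_s\le1\}.\]
\end{defn}

Always $\cc^s\le\hc^s$, and Lemma \ref{l:content} gives converses. Since $K$ need not be Ahlfors regular, we define large intersection classes through Baire category.

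\begin{defn}
Let $\mathcal A_t$ be the set of tame $m$ with $[m]_t<1$ and $[m]_{t'}<\infty$ for some $t'>t$. Let $\mathcal M_t$ be its weak closure. A set $E\subset K$ belongs to $\scg^s(K)$ if, for every $0<t<s$, the measures carried by $E$ are residual in $\mathcal M_t$.
\end{defn}

This class is closed under countable intersections. If $s\le s_*$ and $E\in\scg^s(K)$, then $\hdim(E\cap V)\ge s$ for every open $V$ meeting $K$ (Corollary \ref{c:dim}).

\begin{thm}[Mass transference principle]\label{t:MTP}
Let $0<s<d$ and let $\nu$ be a self-affine measure. For $n$ in an infinite set of integers, let $U_n\subset K$ be relatively open and let $\cw_n\subset\Lambda^n$. Suppose that
\begin{enumerate}
\item $\sum_{w\in\cw_n}\nu(K_w)\to1$;
\item $\varphi^s(A_w)\,\cc^s(U_n)\ge\nu(K_w)$ for every $w\in\cw_n$.
\end{enumerate}
Then
\[\limsup_{n\to\infty}\bigcup_{w\in\cw_n}\phi_w(U_n)\in\scg^s(K).\]
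\end{thm}

Our first application says that the natural cover of a shrinking target set is optimal.

\begin{thm}\label{t:open}
Let $U_n\subset K$ be non-empty and relatively open, let $W=\limsup T^{-n}U_n$, and let
\[s=\inf\Big\{t\in(0,d]:P(t)+\limsup_{n\to\infty}\tfrac1n\log\hc^t(U_n)<0\Big\}.\]
Then $\hdim W\le s$. Moreover, $\hdim W=s$ and $W\in\scg^s(K)$ in each of the following cases:
\begin{enumerate}
\item $d\le3$;
\item $s\le2$;
\item the targets are cylinders, $U_n=K_{v_n}$.
\end{enumerate}
In case $(3)$, $\hc^t(U_n)$ may be replaced by $\varphi^t(A_{v_n})$ in the definition of $s$.
\end{thm}

Thus, under (Z), the pressure formula for cylinder targets known for generic translations \cite{KR,BT} holds for every strongly separated translation. The second application is the non-conformal form of the Hill--Velani formula.

\begin{thm}\label{t:balls}
Let $f:K\to(0,\infty)$ be continuous and let $s$ solve $P(s,f)=0$. Then $\hdim W(y,f)\le s$ for all $y\in K$. Moreover, $\hdim W(y,f)=s$ and $W(y,f)\in\scg^s(K)$
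\begin{enumerate}
\item for $\mu$-almost every $y$, whenever $\mu$ is ergodic and $\dim\mu\ge s$;
\item for every $y\in K$, if $s\le1$;
\item for every $y\in K$ outside a set of zero $\mathcal H^s$-measure, if $s\le2$ or $d\le3$.
\end{enumerate}
\end{thm}

Here $s<s_*$, so fully supported measures as in (1) always exist.

\begin{rem}
Exceptional centres can occur when $s>1$. Suppose that $K\subset[0,1]^2$, that $\phi_1(0)=0$, and that $A_1$ has positive entries. Then $K\cap B(0,r)$ lies in a cylinder $K_{1\cdots1}$ of diameter $O(r)$. For $1<t<2$ its content is therefore $O(r^{1+\kappa(t-1)})$ with a fixed $\kappa>1$. For constant $f$ with $s>1$, Theorem \ref{t:open} then gives $\hdim W(0,f)<s$. A hypothesis like (Z) is also needed: Theorem \ref{t:open} fails for Bedford--McMullen carpets, already with $U_n=K$.
\end{rem}

\begin{rem}
No domination or bunching is assumed. Two questions are left open. We do not know whether Theorem \ref{t:open} holds for all open targets when $d\ge4$ and $s>2$; what is missing is only the comparison of $\cc^t$ with Hausdorff content, which leads to a problem of Kakeya type. Also, in contrast with \cite{He}, our targets do not move with $w$, so recurrence sets are not covered.
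\end{rem}

\begin{rem}
The core of the proof is Proposition \ref{p:key}, a sharp multislicing estimate in the sense of B\'enard and W.~He \cite{BH}. Its closest relatives are the projection theorems of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} for spread-out families of planes. Comparing two nearby Oseledets flags is also central in \cite{LPZ}, following an idea of Wu \cite{Wu}. We use none of these results. Our argument combines Gaussian channel identities \cite{GSV,PP} with an entropy inequality of Kru\v zkov type \cite{Kru}. The way it obtains uniformity from two product structures recalls the method of Einsiedler and Katok \cite{EK}.
\end{rem}

Section \ref{s:pre} collects the known results that we use. Section \ref{s:key} proves the multislicing estimate, and Section \ref{s:MTP} deduces Theorem \ref{t:MTP}. Theorems \ref{t:open} and \ref{t:balls} are proved in Sections \ref{s:open} and \ref{s:balls}.

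\section{Preliminary}\label{s:pre}

We write $\lesssim$ for an inequality up to a constant factor, and $\|m\|$ for the mass of $m$. A \emph{part} of $m$ is a measure $m'\le m$. Put
\[[m]_{s,\rho}=\sup_S\frac{m(S)}{\max\{|S|,\rho\}^s},\qquad \mu^n*\lambda=\sum_{|w|=n}\mu(K_w)\,\phi_w\lambda.\]
A probability measure $\lambda$ on $K$ satisfies $1\le[\lambda]_{s,\rho}\le\rho^{-s}$ for $\rho\le1$. Covering ellipsoids by balls, as in \cite{F88}, gives
\begin{equation}\label{e:cover}
\hc^s(AS)\lesssim\varphi^s(A)\,\hc^s(S).
\end{equation}

An ergodic measure has an entropy $h$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$, where $\alpha_i(A_w)=e^{-\chi_in+o(n)}$ for typical words of length $n$. We set
\[\Phi(s)=\sum_is_i\chi_i.\]
If $\nu$ is self-affine of order $q$, then $\bar\nu=q^{-1}\sum_{j<q}T^j\nu$ is ergodic, so $\nu$ is tame. By the entropy and exponents of $\nu$ we mean those of $\bar\nu$. Outside a set of words of total $\nu$-measure $o(1)$,
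\begin{equation}\label{e:typical}
\nu(K_w)=e^{-hn+o(n)},\qquad\varphi^s(A_w)=e^{-\Phi(s)n+o(n)}\qquad(|w|=n).
\end{equation}
The system $\{\phi_w\}_{|w|=q}$ again satisfies (S) and (Z), since the relevant Zariski closure contains all $q$th powers in $\mathrm{SL}_d(\R)$. So statements about a single self-affine measure reduce to the case $q=1$.

By \cite{GM}, condition (Z) makes the action on $\wedge^i\R^d$ strongly irreducible and proximal for $1\le i<d$. The following facts are then classical. They also hold for the transposed matrices.

\begin{thm}[{\cite[Part A, Chapter III]{BL}}]\label{t:RM}
Let $g_1,g_2,\dots$ be independent and identically distributed on $\{A_j\}_{j\in\Lambda}$, with full support. Let $1\le i<d$.
\begin{enumerate}
\item We have $\chi_1<\dots<\chi_d$. For each $x\ne0$, almost surely $\frac1n\log\|{\wedge^i}(g_n\cdots g_1)x\|\to-(\chi_1+\dots+\chi_i)$.
\item Almost surely, all limit points of $\wedge^i(g_1\cdots g_n)/\|{\wedge^i}(g_1\cdots g_n)\|$ have rank one and the same range $\ell_i$. The law of $\ell_i$ gives no mass to any hyperplane.
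\item The law of the line through $\wedge^i(g_1\cdots g_n)x$ converges to the law of $\ell_i$, uniformly in $x\ne0$.
\end{enumerate}
\end{thm}

We lift an ergodic measure $\mu$ to the two-sided shift $(\Lambda^{\mathbb Z},\sigma)$. Write $\omega^-=(\omega_j)_{j\le0}$ and $\omega|l=\omega_1\cdots\omega_l$, and let $\pi\omega$ be the point of $\bigcap_lK_{\omega|l}$. Let $V_i(A)$ be the span of right singular vectors of $A$ for the $d-i$ smallest singular values. Call $i$ a \emph{gap} if $\chi_i<\chi_{i+1}$ or $i=d$. At a gap, $V_i(\omega)=\lim_lV_i(A_{\omega_{-l}}\cdots A_{\omega_0})$ exists almost surely, by Oseledets' theorem.

\begin{thm}[Feng {\cite[Theorems 1.2--1.4]{Feng}}]\label{t:LY}
Every ergodic $\mu$ is exact dimensional. There are $\gamma_1,\dots,\gamma_d\in[0,1]$ such that $\dim\mu=\sum\gamma_i$ and, at every gap $i$,
\[H\big(\omega_1\mid\omega^-,\ \pi\omega+V_i(\omega)\big)=h-\sum_{j\le i}\gamma_j\chi_j.\]
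In particular $h=\sum\gamma_i\chi_i$, by \textup{(S)}.
\end{thm}

Here the transverse dimension of a multiple exponent is shared equally among its indices. The next lemma is a simple case of the variational principle in \cite{MS}, with a potential added.

\begin{lem}\label{l:var}
Let $0<s<d$, let $f\ge0$ be continuous, and let $\varepsilon>0$. Some self-affine measure $\nu$ satisfies $h-\Phi(s)-s\int f\,d\bar\nu\ge P(s,f)-\varepsilon$.
\end{lem}

\begin{proof}
Fix $\delta>0$. By Theorem \ref{t:RM}(2),(3), there are $l$ and $c>0$ such that a uniformly chosen $v\in\Lambda^l$ satisfies $\Prob(|\langle y,\wedge^iA_vx\rangle|<c)\le\delta$ for all $i$ and all unit vectors $x,y$. Choose $w\in\Lambda^m$ independently, with probability proportional to $\varphi^s(A_w)\sup_{K_w}e^{-sS_mf}$. Let $\nu$ be the self-affine measure of order $q=m+l$ given by the law of $wv$. As $m\to\infty$,
\[qh\ge H(w)=mP(s,f)-\E\log\varphi^s(A_w)+sq\int f\,d\bar\nu+o(m).\]
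By Theorem \ref{t:RM}(1) and the choice of $l$,
\[-q(\chi_1+\dots+\chi_i)\ge\inf_{\|x\|=1}\E\log\|{\wedge^i}(A_wA_v)x\|\ge\E\log\|{\wedge^i}A_w\|-C\delta m-o(m),\]
where $C$ depends only on the matrices. For $i=d$ this is immediate. Interpolating between consecutive $i$ gives $-q\Phi(s)\ge\E\log\varphi^s(A_w)-C\delta m-o(m)$. Add the two estimates, and take $\delta$ small and $m$ large.
\end{proof}

\section{Frostman measures under random matrix products}\label{s:key}

\begin{prop}\label{p:key}
Let $\nu$ be a self-affine measure of order one, $0<s<d$ and $L>0$. Let $N$ run through a sequence tending to infinity, let $\rho_N=e^{-LN+o(N)}$, and let $\lambda_N$ be any probability measures on $K$. Then there are parts $\lambda_{N,w}$ of $\lambda_N$, for $w\in\Lambda^N$, such that
\[\sum_{|w|=N}\nu(K_w)\|\lambda_{N,w}\|\to1,\qquad\max_w\,[\phi_w\lambda_{N,w}]_{s,\rho_N}\le e^{\Phi(s)N+o(N)}[\lambda_N]_{s,\rho_N}.\]
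\end{prop}

We will record the measures of boxes adapted to the random product in a function $\ce$ on $\R^d$, whose derivative $\partial_i\ce$ is the dimension carried by the $i$th coordinate. The main point is that these dimensions fill up in order: coordinate $i+1$ carries nothing unless coordinate $i$ is full.

Write $\Delta_a=\operatorname{diag}(e^{a_1},\dots,e^{a_d})$ for $a\in\R^d$. Let $e_i$ be the basis vectors and $e_{ij}$ the matrix units. Subscripts on the functions $p$, $F$ and $E$ below denote partial derivatives.

\subsection{Gaussian observations}
Let $V$ be a bounded random vector in $\R^d$, let $Z$ be an independent standard Gaussian vector, and let $p=e^F$ be the density of $Y=V+Z$. With $\mathsf h$ denoting differential entropy, $I(V)=\mathsf h(Y)-\mathsf h(Z)$ is the mutual information of $V$ and $Y$. Fix $i\ne j$ and put
\[R=\E[V\mid Y]-V,\qquad\varsigma^2=\E F_{ij}(Y)^2,\qquad\Theta=\E\big[F_i(Y)^2(1+F_{jj}(Y))\big].\]

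\begin{lem}\label{l:gauss}
The following hold, with constants independent of $V$.
\begin{enumerate}
\item All moments of $R$ are bounded, $0\le\Theta\lesssim1$, and $\E[(1-R_i^2)R_j^2]=\Theta+O(\varsigma)$.
\item For $|c|\le1$, $I((\Id+ce_{ij})V)=I(V)+\frac12c^2\Theta+O(|c|\varsigma+|c|^3)$.
\item The function $E(a)=I(\Delta_aV)$ is smooth, $E_i(0)=\E R_i^2\in[0,1]$, and $E_{ij}(0)=-2\varsigma^2$.
\item $I(MV)\le I(V)+d\log^+\|M\|$ for every matrix $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Each ratio $\partial^\alpha p/p$, evaluated at $Y$, is the conditional expectation of a fixed polynomial in $Z$. So the derivatives of $F$ have bounded moments, and so does $R=Z-\E[Z\mid Y]$. If $G$ is a polynomial in these derivatives, integration by parts gives $\E\,\partial_kG=-\E[F_kG]$. Repeating this and applying Cauchy--Schwarz shows that $\E[G\,\partial^\alpha F_{ij}]=O(\varsigma)$. Taking $G=F_i(1+F_{jj})$ with $k=i$, and $G=F_i^2F_j$ with $k=j$, we obtain
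\begin{equation}\label{e:theta}
-\E[F_{ii}(1+F_{jj})]=\Theta+O(\varsigma),\qquad\E[F_i^2(1-F_j^2)]=\Theta+O(\varsigma).
\end{equation}

(1) The derivatives of $F(y)+|y|^2/2$ are the cumulants of $V$ given $Y=y$. Hence $\E[R_j^2\mid Y]=1+F_{jj}$, which shows $\Theta\ge0$, and
\[\E[(1-R_i^2)R_j^2\mid Y]=-F_{ii}(1+F_{jj})-2F_{ij}^2-F_{iijj}.\]
Take expectations and use \eqref{e:theta}.

(2) The shear has determinant one, so the left side equals $k(c)-\mathsf h(Z)$, where $k(c)=\mathsf h(V+(\Id-ce_{ij})Z)$. The noise has covariance $\Id-c(e_{ij}+e_{ji})+c^2e_{ii}$. Thus the density, still written $p=e^F$, satisfies $\partial_cp=cp_{ii}-p_{ij}$, and
\[k'(c)=\int p\,(F_{ij}-cF_{ii}).\]
Further derivatives are integrals of $p$ against polynomials in $c$ and the ratios $\partial^\alpha p/p$. So $k'''$ is bounded for $|c|\le1$. Also $k'(0)=O(\varsigma)$. Since $p_{ij}/p=F_{ij}+F_iF_j$,
\[k''(0)=\E F_i^2-\E[(F_{ij}+F_iF_j)F_{ij}]-\E(F_{ij}+F_iF_j)^2=\Theta+O(\varsigma)\]
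by \eqref{e:theta}. Taylor's formula gives (2).

(3) We have $E(a)=\mathsf h(V+\Delta_{-a}Z)+\sum a_k-\mathsf h(Z)$. In terms of the variances $v_k=e^{-2a_k}$, the density satisfies $\partial_{v_k}p=\frac12p_{kk}$. Hence $E_i=1-v_i\E F_i^2$, which at $a=0$ equals $1+\E F_{ii}=\E R_i^2$. Moreover,
\[\partial_{v_j}\E F_i^2=\E\big[\tfrac12\partial_j^2(F_i^2)+F_i\,\partial_i(F_{jj}+F_j^2)\big]=-\E F_{ij}^2\]
by integration by parts.

(4) If $\|M\|\le1$, then $MV+Z$ can be simulated by applying $M$ to $Y$ and adding independent noise, so $I(MV)\le I(V)$. By (3), $I(e^xV)\le I(V)+dx$ for $x\ge0$.
\end{proof}

\subsection{A comparison principle}
Call a Lipschitz function $E:\R^d\to\R$ \emph{admissible} if $0\le E_i\le1$ for all $i$ and
\[E(a\vee b)+E(a\wedge b)\le E(a)+E(b),\]
with maxima and minima taken coordinatewise. For smooth $E$, the inequality means that $E_{ij}\le0$ for $i\ne j$. By Lemma \ref{l:gauss}(3), $a\mapsto I(\Delta_aV)$ is admissible. Put
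\[\cd=[0,1]\times[0,L],\qquad a(n,\tau)=(\tau-n\chi_1,\dots,\tau-n\chi_d)\quad\text{for }(n,\tau)\in\cd.\]
Let $E$ be smooth and admissible, and let $b\in\R^d$. Along $a(n,\tau)+b$ we have $(\partial_n+\chi_i\partial_\tau)E_i=\sum_j(\chi_i-\chi_j)E_{ij}$. When we sum over $i\le l$, the terms with $j\le l$ cancel:
\begin{equation}\label{e:div}
\sum_{i\le l}(\partial_n+\chi_i\partial_\tau)E_i=\sum_{i\le l<j}(\chi_j-\chi_i)|E_{ij}|\ge0.
\end{equation}
The left side is the divergence of a bounded vector field. Applying this to $E(N\,\cdot)/N$ and integrating, we get, uniformly in $E$ and $b$,
\begin{equation}\label{e:mixed}
\int_\cd|E_{ij}|\big(N(a(n,\tau)+b)\big)\,dn\,d\tau\lesssim1/N\qquad(i\ne j).
\end{equation}

Let $\kappa_\delta$ be a smooth probability density supported in $(-\delta,\delta)^d$. For admissible $\ce$, put $\ce^\delta(a)=\int\ce(a+b)\kappa_\delta(b)\,db$ and $\gamma_i^\delta(n,\tau)=\partial_i\ce^\delta(a(n,\tau))$.

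\begin{lem}\label{l:comp}
Let $\ce$ be admissible, and suppose that
\begin{equation}\label{e:order}
\liminf_{\delta\to0}\int_\cd\sum_{i<d}(1-\gamma_i^\delta)\gamma_{i+1}^\delta=0.
\end{equation}
Let $\Psi(n,\tau)=\beta+\ce(a(n,\tau))-s\tau+n\Phi(s)$, where $\beta\in\R$. If $\Psi\ge0$ on the sides $n=0$ and $\tau=0$ of $\cd$, then $\Psi\ge0$ on $\cd$.
\end{lem}

\begin{proof}
Define $\Psi^\delta$ in the same way from $\ce^\delta$, and put
\[q_i=s_i-\gamma_i^\delta,\qquad\eta=\sum q_i^+,\qquad\zeta=\sum\chi_iq_i^+.\]
Then $\partial_\tau\Psi^\delta=-\sum q_i$ and $\partial_n\Psi^\delta=\sum\chi_iq_i$. With $k=\lfloor s\rfloor$, we have $q_i\ge0$ for $i\le k$ and $q_i\le0$ for $i\ge k+2$. Apply \eqref{e:div} with $l=k+1$ where $q_{k+1}>0$, and with $l=k$ elsewhere. This gives $\partial_n\eta+\partial_\tau\zeta\le0$ almost everywhere.

Let $\psi\ge0$ be smooth, with compact support in $(-\infty,0)$. Then
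\[\partial_n\big(\psi(\Psi^\delta)\eta\big)+\partial_\tau\big(\psi(\Psi^\delta)\zeta\big)\le\psi'(\Psi^\delta)\sum_{i,j}(\chi_j-\chi_i)q_i^+q_j.\]
By antisymmetry we may replace $q_j$ by $-q_j^-$ on the right. The product $q_i^+q_j^-$ vanishes unless $i<j$, and in that case
\[q_i^+q_j^-\le(1-\gamma_i^\delta)\gamma_j^\delta\le\sum_{i\le r<j}(1-\gamma_r^\delta)\gamma_{r+1}^\delta.\]
For the last step, take independent bits with means $\gamma_r^\delta$: if bit $i$ is $0$ and bit $j$ is $1$, some adjacent pair reads $01$. So the right side tends to zero in $L^1(\cd)$ along a sequence $\delta\to0$.

For small $\delta$, $\psi(\Psi^\delta)$ vanishes on the two given sides. Integrate over $[0,n]\times[0,\tau]$, and use $\zeta\ge0$ and $\eta\ge-\partial_\tau\Psi^\delta$. In the limit, $\int_{\Psi(n,\tau)}^{\Psi(n,0)}\psi\le0$. As $\psi$ is arbitrary and $\Psi(n,0)\ge0$, we conclude that $\Psi(n,\tau)\ge0$.
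\end{proof}

\subsection{Resampling the matrices}
Let $g=(g_1,g_2,\dots)$ be independent matrices chosen with the weights of $\nu$. Write
\[G_n=g_n\cdots g_1=k_nD_nu_n,\]
with $k_n$ orthogonal, $D_n$ positive diagonal, and $u_n$ upper triangular unipotent. By Theorem \ref{t:RM}(1), $\frac1n\log(D_n)_{ii}\to-\chi_i$ almost surely. Also $u_{n+1}u_n^{-1}=D_n^{-1}v_nD_n$, where $v_n$ is the unipotent factor of $g_{n+1}k_n$ and is bounded. Hence $u_n$ converges almost surely to a matrix $u$.

For an orthogonal $k$, let $u^k$ be the corresponding limit for the sequence $G_nk$. Let $\tilde u_n$ be $u^{k_n}$, computed from $g_{n+1},g_{n+2},\dots$. Uniqueness of the decomposition gives
\begin{equation}\label{e:tail}
D_nu=\tilde u_nD_nu_n,\qquad G_n=k_n\tilde u_n^{-1}D_nu.
\end{equation}

The wedge product of the first $i$ rows of $u^k$ spans $(\wedge^ik^{\mathsf T})\ell_i$, where $\ell_i$ comes from Theorem \ref{t:RM}(2) for the transposes. So the law of $u^k$ depends continuously on $k$. The entry $u^k_{i,i+1}$ is a ratio of two coordinates of this wedge product, so its law has no atoms. By compactness, for each $\varepsilon>0$ there is $M$ such that
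\begin{equation}\label{e:spread}
\Prob(\|u^k\|>M)\le\varepsilon,\qquad\Prob(|u^k_{i,i+1}-z|<1/M)\le\varepsilon\qquad\text{for all }k,\ i,\ z.
\end{equation}

Let $X$ have law $\lambda_N$ and be independent of $g$, and put $\xi=uX$. Fix $i<d$ and let $j=i+1$. Let $\varsigma_N(a)$ and $\Theta_N(a)$ be the quantities of Lemma \ref{l:gauss} for $V=\Delta_{Na}\xi$, computed with $g$ held fixed. Define
\[n_r(a)=\frac{a_r-a_{r+1}}{\chi_{r+1}-\chi_r}\qquad(1\le r<d),\]
and note that $n_r(a(n,\tau))=n$.

\begin{lem}\label{l:resample}
Suppose that $n_i(a)>0$ and $n_i(a)>n_r(a)$ for all $r\ne i$. Along any sequence of $N$ for which $\E\varsigma_N(a)^2\to0$, we have $\E\Theta_N(a)\to0$.
\end{lem}

\begin{proof}
Fix $0<\varepsilon<1/4$, take $M$ from \eqref{e:spread}, and fix $0<\theta<1/(2M)$. Put
\[c_r(n)=e^{N(a_r-a_{r+1})}(D_n)_{r+1,r+1}/(D_n)_{rr},\]
and let $n_*$ be the first $n$ with $c_i(n)\le\theta$. For large $N$ we have $\theta\lesssim c_i(n_*)\le\theta$, with a constant depending only on the matrices. Almost surely $n_*/N\to n_i(a)$, so $c_r(n_*)$ tends to zero exponentially in $N$ for $r\ne i$.

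Let $g'$ agree with $g$ up to the stopping time $n_*$ and be chosen independently afterwards. Write $u'$ for its limit, and $\tilde u,\tilde u'$ for the two tail matrices at time $n_*$. The pair $(g,g')$ is exchangeable. Consider the symmetric event
\[\Omega=\{\|\tilde u\|,\|\tilde u'\|\le M,\ \text{and }c_r(n_*)\le1/N\text{ for }r\ne i\}.\]
By \eqref{e:tail}, $\Delta_{Na}u'=B\Delta_{Na}u$, where $B$ is upper unipotent and
\[B_{kl}=(\tilde u'\tilde u^{-1})_{kl}\prod_{k\le r<l}c_r(n_*)\qquad(k<l).\]
So, uniformly on $\Omega$, $B=\Id+ce_{ij}+o(1)$, where $c=c_i(n_*)(\tilde u'_{ij}-\tilde u_{ij})$ and $|c|\le2M\theta$. Exchangeability and Lemma \ref{l:gauss}(2),(4) give
\begin{align*}
0&=\E\,1_\Omega\big(I(\Delta_{Na}u'X)-I(\Delta_{Na}uX)\big)\\
&=\tfrac12\E[1_\Omega c^2\Theta_N(a)]+O(M^3\theta^3)+o(1).
\end{align*}
The variable $\Theta_N(a)$ is non-negative, bounded, and depends only on $g$. Given $g$, by \eqref{e:spread}, the probability that $\|\tilde u'\|\le M$ and $|c|\ge c_i(n_*)/M$ is at least $1/2$. The other conditions in $\Omega$ depend only on $g$, and they fail with probability at most $\varepsilon+o(1)$. Therefore $\limsup\E\Theta_N(a)\lesssim\varepsilon+M^5\theta$. Let $\theta\to0$ and then $\varepsilon\to0$.
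\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
It suffices to show that, for each $\tau\in[0,L]$ and $\varepsilon>0$, with probability tending to one,
\begin{equation}\label{e:goal}
\lambda_N\big(X+G_N^{-1}\bar B(0,e^{-\tau N})\big)\le e^{(\Phi(s)-s\tau+\varepsilon)N}[\lambda_N]_{s,\rho_N}.
\end{equation}
Indeed, $G_N$ has the law of $A_w$. We then restrict $\lambda_N$ to the points satisfying \eqref{e:goal} for all $\tau$ in a finite $\varepsilon$-net of $[0,L]$, and let $\varepsilon\to0$ slowly. In proving \eqref{e:goal} we may pass to subsequences. So assume that $\frac1N\log[\lambda_N]_{s,\rho_N}\to\beta\in[0,sL]$.

\smallskip\noindent\textbf{Step 1: the limit function.}
Let $m=u\lambda_N$ be the law of $\xi$ given $g$. Let $Q_a(\xi)$ be the dyadic box with sides $2^{-\lfloor a_k/\log2\rfloor}$ that contains $\xi$, and put $J(a)=-\log m(Q_a(\xi))$. The function $J$ is non-negative and non-decreasing. Summing over boxes, we find that, given $g$,
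\[\E e^{J(a')-J(a)}\lesssim e^{\sum(a'_k-a_k)}\quad(a\le a'),\qquad\E e^{J(a\vee b)+J(a\wedge b)-J(a)-J(b)}\le1.\]
Also $\E e^{J(0)}$ is bounded in terms of $\|u\|$. Hence, along a subsequence, the random functions $\ce_N(a)=J(Na)/N$ converge in law on $\mathbb Q^d$. By Markov's inequality, the limit extends almost surely to an admissible function $\ce\ge0$. In a Skorokhod representation the convergence is locally uniform, by monotonicity. So point values and integrals against test functions converge jointly in law.

\smallskip\noindent\textbf{Step 2: replacing boxes by noise.}
Hold $g$ fixed. Take independent Brownian motions $W_1,\dots,W_d$, independent of $\xi$, and put
\[Z_k(a)=e^{-a_k}W_k(e^{2a_k}),\quad Y(a)=\Delta_a\xi+Z(a),\quad R(a)=\Delta_a\big(\E[\xi\mid Y(a)]-\xi\big),\]
\[\iota(a)=-\log\int\exp\Big(Z(a)\cdot\Delta_a(x-\xi)-\tfrac12|\Delta_a(x-\xi)|^2\Big)\,dm(x).\]
Restricting the integral to $Q_a(\xi)$ gives $\iota(a)\le J(a)+C(1+|Z(a)|)$. In the other direction, integrating out $Z(a)$ gives
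\[\E e^{J(a)-\iota(a)-|Z(a)|^2/2}\le\iint e^{-|\Delta_a(x-x')|^2/4}\,\frac{dm(x)\,dm(x')}{m(Q_a(x'))}\lesssim1.\]
Consequently
\begin{equation}\label{e:iota}
\E|\iota(a)-J(a)|\lesssim1.
\end{equation}
After normalisation, the integrand defining $\iota$ is the posterior density of $\xi$. It\^o's formula in the time $e^{2a_i}$ therefore gives $d\iota=R_i^2\,da_i-e^{-a_i}R_i\,dW_i$. Since $\E R_i^2\le1$,
\begin{equation}\label{e:ito}
\E\Big|\iota(a+xe_i)-\iota(a)-\int_0^xR_i(a+ye_i)^2\,dy\Big|^2\le2x\qquad(x\ge0).
\end{equation}

Let $E(a)=I(\Delta_a\xi)$. If $a\le a'$, then $\xi$ and $Y(a)$ are independent given $Y(a')$. If also $a_i=a_i'$, Pythagoras' theorem and Lemma \ref{l:gauss}(3) give
\[\E(R_i(a)-R_i(a'))^2=E_i(a)-E_i(a').\]
The right side is an integral of mixed derivatives of $E$. Now let $b_i=b'_i$. Comparing both $b$ and $b'$ with $b\wedge b'$ and using \eqref{e:mixed}, we obtain
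\begin{equation}\label{e:move}
\int_\cd\E\big|R_i(N(a+b))-R_i(N(a+b'))\big|^2\lesssim|b-b'|.
\end{equation}
Here and in Step 3, $a$ stands for $a(n,\tau)$. The estimates \eqref{e:iota}--\eqref{e:move} hold for every index $i$ and are uniform in $g$.

\smallskip\noindent\textbf{Step 3: the coordinates fill up in order.}
From now on expectations include $g$. Fix $\delta>0$ and $i<d$, and let $j=i+1$. Put
\[\Gamma_k=\int R_k(N(a+b))^2\kappa_\delta(b)\,db.\]
By \eqref{e:iota}, \eqref{e:ito} and integration by parts, $\Gamma_k$ differs from $-\int\ce_N(a+b)\,\partial_k\kappa_\delta(b)\,db$ by $o(1)$ in $L^1$. So $(\Gamma_i,\Gamma_j)$ converges in law to $(\gamma_i^\delta,\gamma_j^\delta)$. Its moments are bounded, and hence
\begin{equation}\label{e:limit}
\E\int_\cd(1-\gamma_i^\delta)\gamma_j^\delta=\lim_{N\to\infty}\iint H_N(b,b')\kappa_\delta(b)\kappa_\delta(b')\,db\,db',
\end{equation}
where
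\[H_N(b,b')=\int_\cd\E\Big[\big(1-R_i(N(a+b))^2\big)R_j(N(a+b'))^2\Big]\]
is uniformly bounded.

Given $b,b'\in(-\delta,\delta)^d$, define $b''$ by
\[b''_i=b_i,\qquad b''_j=b'_j,\qquad n_r(b'')=n_i(b'')-\delta\quad(r\ne i).\]
Then $|b''|\lesssim\delta$. By \eqref{e:move} for $i$ and for $j$, Cauchy--Schwarz and the moment bounds,
\[H_N(b,b')=H_N(b'',b'')+O(\sqrt\delta).\]
By \eqref{e:mixed} and Lemma \ref{l:gauss}(3), $\int_\cd\E\varsigma_N(a+b'')^2\to0$. Thus every subsequence has a further subsequence along which the integrand tends to zero almost everywhere. Outside a strip $n\le C\delta$, the point $a+b''$ satisfies the hypothesis of Lemma \ref{l:resample}. That lemma and Lemma \ref{l:gauss}(1) give $\limsup|H_N(b'',b'')|\lesssim\delta$. So \eqref{e:limit} is $O(\sqrt\delta)$. By Fatou's lemma, \eqref{e:order} holds almost surely.

\smallskip\noindent\textbf{Step 4: conclusion.}
Define $\Psi$ as in Lemma \ref{l:comp}. Clearly $\Psi(n,0)\ge0$. The set $u^{-1}Q_{Na(0,\tau)}(\xi)$ has diameter $O(\|u^{-1}\|e^{-\tau N})$, so $\Psi(0,\tau)\ge0$ for $\tau\le L$ by the definition of $\beta$. The lemma yields, almost surely,
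\begin{equation}\label{e:final}
\ce(a(1,\tau))\ge s\tau-\Phi(s)-\beta.
\end{equation}
By \eqref{e:tail} and \eqref{e:spread}, with probability tending to one,
\[uG_N^{-1}\bar B(0,e^{-\tau N})=D_N^{-1}\tilde u_N\bar B(0,e^{-\tau N})\subset Q:=e^{\varepsilon N}\Delta_{Na(1,\tau)}^{-1}[-1,1]^d.\]
Summing over boxes gives $\E[m(\xi+Q)e^{J(Na(1,\tau))}]\lesssim e^{d\varepsilon N}$. Markov's inequality and \eqref{e:final} now prove \eqref{e:goal}, with $(d+2)\varepsilon$ in place of $\varepsilon$.\qed

\section{Proof of Theorem \ref{t:MTP}}\label{s:MTP}

\subsection{Pulling back a target}
We apply Proposition \ref{p:key} in short steps. In each step, separation allows us to add up the contributions of different words.

\begin{prop}\label{p:pull}
Let $\nu$ be self-affine of order $q$, let $0<s<d$, and suppose that $\kappa=h-\Phi(s)\ge0$. Let $n\to\infty$ through a set of multiples of $q$, and let $\rho_n=e^{-Ln}$ with $L>0$. If $\lambda_n$ are probability measures on $K$ with $[\lambda_n]_{s,\rho_n}\le e^{\kappa n+o(n)}$, then $\nu^n*\lambda_n$ has a part $\theta$ with $\|\theta\|\to1$ and $[\theta]_{s,\rho_n}\le e^{o(n)}$.
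\end{prop}

\begin{proof}
Assume $q=1$. Fix $k$, and write $n=N_1+\dots+N_k$ with $N_j=n/k+O(1)$. Start from $\theta_0=\lambda_n$. Given $\theta_{j-1}$, take its parts $\theta_{j-1,w}$ from Proposition \ref{p:key} with $N=N_j$. Let $\theta_j$ be the normalisation of $\sum\nu(K_w)\phi_w\theta_{j-1,w}$, where the sum runs over the words of length $N_j$ satisfying \eqref{e:typical}. The normalising factor tends to one.

By (S), distinct cylinders of level $N$ are at distance at least $c^N$, for a fixed $c>0$. A set of diameter less than $c^{N_j}$ meets at most one cylinder of level $N_j$. For larger sets we bound the measure by one. Thus
\[[\theta_j]_{s,\rho_n}\le e^{o(n)}\max\big\{e^{-\kappa n/k}[\theta_{j-1}]_{s,\rho_n},\ c^{-sn/k}\big\}.\]
It follows that $[\theta_k]_{s,\rho_n}\le c^{-sn/k}e^{o(n)}$, while $\theta_k\le(1+o(1))\,\nu^n*\lambda_n$. Let $k\to\infty$ slowly.
\end{proof}

The first assertion of the next corollary is the dimension formula of \cite{BHR,Rap,LPZ}, which we recover along the way.

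\begin{cor}\label{c:dim}
Every self-affine measure $\nu$ satisfies $h=\Phi(\dim\nu)$, and $\gamma_i\ge s_i$ for all $i$ whenever $s\le\dim\nu$. There are self-affine measures of dimension greater than any given $t<s_*$. If $s\le s_*$ and $E\in\scg^s(K)$, then $\hdim(E\cap V)\ge s$ for every open $V$ meeting $K$.
\end{cor}

\begin{proof}
By Theorem \ref{t:LY}, $h=\sum\gamma_i\chi_i\ge\Phi(\dim\nu)$. As the exponents are distinct, equality forces $\gamma_i=s_i$ for $s=\dim\nu$. Suppose the inequality is strict. Choose $s\in(\dim\nu,d)$ with $\kappa=h-\Phi(s)>0$, and apply Proposition \ref{p:pull} with $\lambda_n=\nu$ and $L=\kappa/s$. Since $\nu^n*\nu=\nu$, at least $\rho_n^{-s+o(1)}$ balls of radius $\rho_n$ are needed to cover half of $\nu$. This contradicts exact dimensionality.

The second assertion now follows from Lemma \ref{l:var}. For the third, let $0<t<s$. A small multiple of a suitable restriction of a self-affine measure of dimension greater than $t$ lies in $\mathcal A_t$ and charges $V$. So $\{m:m(V)>0\}$ is a non-empty open subset of the compact metrisable space $\mathcal M_t$. It contains a measure carried by $E$. Since $[m]_t\le1$ on $\mathcal M_t$, we get $\hdim(E\cap V)\ge t$.
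\end{proof}

\subsection{Changing the reference measure}
After visiting a target, an orbit must return to typical behaviour without losing dimension on the way. The next lemma controls this passage.

\begin{lem}\label{l:count}
Let $\mu$ be ergodic, $A=\Id$ and $\varepsilon>0$. There are $C$ and $\Omega\subset K$, with $\mu(\Omega)\ge1-\varepsilon$, such that for all $k\ge1$, $\tau\ge0$ and $|S|\le e^{-\tau}$,
\[\sum_{\substack{|v|=k,\ K_v\cap\Omega\ne\emptyset\\ AK_v\cap S\ne\emptyset}}\mu(K_v)\le C\exp\Big(\varepsilon\tau-\sum_i\gamma_i\min\big\{k\chi_i,(\tau+\log\alpha_i(A))^+\big\}\Big).\]
If $\mu$ is self-affine of order one, the same holds for every invertible $A$ with $\|A\|\le1$. In that case $\Omega$ depends on $A$, but $C$ does not.
\end{lem}

\begin{proof}
We use the position of $S$ to predict the letters of $v$ one at a time. At a gap $i$, put $z_i(\omega)=(\omega^-,\pi\omega+V_i(\omega))$. Approximating the conditional probabilities in Theorem \ref{t:LY}, we choose probability vectors $p_i(\cdot\mid z)$ on $\Lambda$, bounded away from zero and uniformly continuous in $z$, with
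\begin{equation}\label{e:predict}
\int\log p_i(\omega_1\mid z_i(\omega))\,d\mu\ge-h+\sum_{j\le i}\gamma_j\chi_j-\varepsilon.
\end{equation}
Let $\eta>0$ be small in terms of $\varepsilon$ and these functions, and put $B_l=AA_{\omega|l}$. There are a constant $C$ and a compact set $\hat\Omega$ of measure at least $1-\varepsilon$ on which, for all $l\ge0$ and all gaps $i$:
\begin{enumerate}
\item[(i)] $|\log\mu(K_{\omega|l})+hl|\le\varepsilon l+C$, and the $l$th Birkhoff sum of the integrand in \eqref{e:predict} is within $\varepsilon l+C$ of its mean;
\item[(ii)] $\log\alpha_i(B_l)\ge\log\alpha_i(A)-(\chi_i+\eta)l-C$;
\item[(iii)] $V_i(B_{l'})$ is $\eta$-close to $V_i(\sigma^{l'}\omega)$ for all but $\eta l+C$ values $l'<l$.
\end{enumerate}
For $A=\Id$ this follows from the theorems of Shannon--McMillan--Breiman, Birkhoff, Oseledets and Egorov. For (iii), apply Birkhoff's theorem to a large set on which the limit defining $V_i(\omega)$ is uniform.

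For self-affine $\mu$ and general $A$, use Theorem \ref{t:RM}(2). Outside a set of small measure, the convergence there is uniform, and the norm of $\wedge^iA$ on $\ell_i$ is at least $c\|{\wedge^i}A\|$ for every $i$, with $c>0$ independent of $A$. Then $\|{\wedge^i}B_l\|$ is comparable to $\|{\wedge^i}A\|\,\|{\wedge^i}A_{\omega|l}\|$. Also, the angle between the top right singular directions of $\wedge^iB_l$ and $\wedge^iA_{\omega|l}$ tends to zero, uniformly in $A$. So (ii) and (iii) persist.

Let $\Omega=\pi\hat\Omega$ and fix $x_0\in S$. Put $l_{d+1}=0$ and
\[l_i=\big\lfloor\min\{k,(\tau+\log\alpha_i(A))^+/\chi_i\}\big\rfloor.\]
Then $\tau/\chi_1\ge l_1\ge\dots\ge l_d$, and $l_i>l_{i+1}$ only at gaps. Define a probability $Q$ on $\Lambda^{l_1}$ as follows. After a prefix $v$ of length $l\in[l_{i+1},l_i)$, choose the next letter with law $p_i(\cdot\mid\tilde z(v))$, where
\[\tilde z(v)=\big(v^-,\ (A\phi_v)^{-1}(x_0)+V_i(AA_v)\big)\]
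and $v^-$ is $v$ extended to the left by a fixed letter.

Suppose that $\omega\in\hat\Omega$, $x\in K_{\omega|k}$ and $Ax\in S$. For $l\in[l_{i+1},l_i)$, the affine subspace in $\tilde z(\omega|l)$ passes within $e^{-\tau}/\alpha_i(B_l)$ of $T^lx$. The distance from $T^lx$ to $\pi\sigma^l\omega$ is exponentially small in $k-l$. By (ii) and (iii), $\tilde z(\omega|l)$ is therefore $O(\eta)$-close to $z_i(\sigma^l\omega)$, except for $O(\eta\tau)+C'$ values of $l$. By (i), \eqref{e:predict} and the choice of $\eta$,
\[\log\frac{Q(\omega|l_1)}{\mu(K_{\omega|l_1})}\ge\sum_i(l_i-l_{i+1})\sum_{j\le i}\gamma_j\chi_j-O(\varepsilon\tau)-C''.\]
The double sum equals $\sum\gamma_i\chi_il_i$. Sum over the possible prefixes $\omega|l_1$, use that $Q$ has mass one, and rescale $\varepsilon$.
\end{proof}

\begin{cor}\label{c:change}
Let $\nu$ be self-affine with $\dim\nu\ge s$, and let $0<\varepsilon<\min\{1,s\}$. There is $C$ with the following properties.
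\begin{enumerate}
\item For every word $v$ there is a part $\nu_v$ of $\nu$, of mass at least $1-\varepsilon$, such that $\phi_v\nu_v(S)\le Cr^{t-\varepsilon}/\varphi^t(A_v)$ whenever $t\le s$ and $|S|\le r\le1$.
\item If $\mu$ is ergodic and $\dim\mu\ge s$, then for every $k$ the measure $\mu^k*\nu$ has a part $\theta$ with $\|\theta\|\ge1-\varepsilon$ and $[\theta]_{s-\varepsilon}\le C$. Here $C$ also depends on $\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{l:count} to $\nu$, in the iterated system, with $A=A_v$ and $k$ large. Let $\nu_v=\nu|_\Omega$. By Corollary \ref{c:dim}, for $|S|\le e^{-\tau}$,
\begin{equation}\label{e:copy}
\phi_v\nu_v(S)\le C\exp\Big(\varepsilon\tau-\sum_is_i(\tau+\log\alpha_i(A_v))^+\Big).
\end{equation}
This implies (1).

For (2), let $\gamma_i$, $\chi_i$ and $\Omega$ refer to $\mu$. Shrinking $\Omega$ slightly, we may assume that $\log\alpha_i(A_v)\ge-(\chi_i+\varepsilon)|v|-C$ whenever $K_v$ meets $\Omega$. Let $\theta=\sum\mu(K_v)\phi_v\nu_v$, summed over such words of length $k$. By Lemma \ref{l:count} and \eqref{e:copy}, $\theta(S)\lesssim e^{O(\varepsilon\tau)-G(\tau)}$, where
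\[G(\tau)=\sum_i\gamma_i\min\{k\chi_i,\tau\}+\sum_is_i(\tau-k\chi_i)^+.\]
If exactly $j$ of the numbers $k\chi_i$ are less than $\tau$, the slope of $G$ is
\[\sum_{i>j}\gamma_i+\min\{j,s\}\ge(s-j)^++\min\{j,s\}=s.\]
So $G(\tau)\ge s\tau$. Rescaling $\varepsilon$ proves (2).
\end{proof}

\subsection{Completion of the proof}
Call a sequence of measures $\theta_n$ \emph{$t$-regular} if there is $t'>t$ with the following property: for each $\varepsilon>0$, there are parts $\theta_n'$ of $\theta_n$ with $\limsup\|\theta_n-\theta_n'\|\le\varepsilon$ and $\limsup[\theta_n']_{t'}<\infty$.

\begin{lem}\label{l:approx}
Let $m_n$ be tame measures converging weakly to $m\in\mathcal A_t$. Suppose that $m_n\le C\theta_n$, where $(\theta_n)$ is $t$-regular. Then $m$ is a weak limit of elements of $\mathcal A_t$, each of which is a part of some $m_n$.
\end{lem}

\begin{proof}
Let $m_n'=(d\theta_n'/d\theta_n)\,m_n$. Then $\limsup\|m_n-m_n'\|\le C\varepsilon$, and $[m_n']_{t'}$ is bounded for large $n$. So there is $r_0>0$ with $m_n'(S)\le\frac12|S|^t$ whenever $|S|\le r_0$. Weak convergence and compactness in the Hausdorff metric give
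\[\limsup_{n\to\infty}\sup_{S\subset K,\ |S|\ge r_0}m_n(S)/|S|^t\le[m]_t<1.\]
Hence $m_n'\in\mathcal A_t$ for large $n$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:MTP}]
Let $\nu$ have order $q$, and put $\kappa=h-\Phi(s)$. By the hypotheses and \eqref{e:typical}, $U_n$ carries a tame probability measure $\lambda_n$ with $[\lambda_n]_s\le e^{\kappa n+o(n)}$. In particular $\kappa\ge0$, so $\dim\nu\ge s$. We use only these measures and condition (1). So we may assume that $q$ divides $n$: otherwise, fix a word $v$ of length $n\bmod q$, and replace $U_n$, $\lambda_n$, $\cw_n$ by $\phi_v(U_n)$, $\phi_v\lambda_n$, $\{w:wv\in\cw_n\}$.

Fix $0<t<s$ and $n_0$, and let $G=\bigcup_{n\ge n_0}\bigcup_{w\in\cw_n}\phi_w(U_n)$. This set is open in $K$, so the measures carried by $G$ form a $G_\delta$ subset of $\mathcal M_t$. It suffices to approximate a given non-zero $m\in\mathcal A_t$ by elements of $\mathcal A_t$ carried by $G$.

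\smallskip\noindent\textbf{Step 1: reduction to $m\le C\nu$.}
As $m$ is tame, it is absolutely continuous with respect to $\mu'=\sum_{|v|=k}\phi_v\mu$, for some $k$ and some ergodic $\mu$. Since $[m]_{t'}<\infty$ for some $t'>t$, we have $\dim\mu>t$. Truncating the density, we may assume that $m\le C\mu'$. For multiples $n$ of $q$, the measures
\[m_n=\sum_{|w|=n}m(K_w)\phi_w\nu\le C\sum_{|v|=k}\phi_v(\mu^{n-k}*\nu)\]
are tame and converge to $m$. The right side is $t$-regular by Corollary \ref{c:change}(2). Each $m_n$ is at most a multiple of $\nu$. By Lemma \ref{l:approx}, we may therefore assume that $m\le C\nu$.

\smallskip\noindent\textbf{Step 2: moving the mass into $G$.}
For $n\ge n_0$, the measures
\[m_n=\sum_{w\in\cw_n}m(K_w)\phi_w\lambda_n\le C\,\nu^n*\lambda_n\]
are tame and carried by $G$. They converge to $m$ by condition (1). By Lemma \ref{l:approx}, it remains to show that $\theta_n=\nu^n*\lambda_n$ is $t$-regular. Fix $t<t'<s$ and $\varepsilon>0$, and let $\alpha=\max\|A_i\|$. We consider three ranges of scales.

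\emph{Case 1: $|S|\le e^{-Ln}$.} If $L$ is large enough, then
\[\theta_n(S)\le\max_w\lambda_n(\phi_w^{-1}S)\le e^{Cn}|S|^s\le|S|^{t'}.\]

\emph{Case 2: $e^{-Ln}\le|S|\le\alpha^n$.} By Proposition \ref{p:pull}, after we remove mass $o(1)$, all such sets have measure at most $e^{o(n)}|S|^s\le|S|^{t'}$.

\emph{Case 3: $|S|\ge\alpha^n$.} Choose $\Omega$ with $\nu(\Omega)\ge1-\varepsilon$ such that $\nu(\bar B(x,r))\le Cr^{t'}$ for all $x\in\Omega$ and $r>0$. Remove from $\theta_n$ the cylinders of level $n$ that miss $\Omega$. The remaining cylinders that meet $S$ lie in one ball of radius $3|S|$ centred in $\Omega$. They have the same mass for $\theta_n$ as for $\nu$, and so their total mass is $O(|S|^{t'})$.

Altogether we have removed mass at most $\varepsilon+o(1)$, which completes the proof.
\end{proof}

\section{Application to open targets}\label{s:open}

\subsection{Comparison of contents}
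The second part of the next lemma adapts C\'ordoba's argument for tubes \cite{Cor}.

\begin{lem}\label{l:content}
Let $0<t<s<s_*$. Then $\cc^t(K_v)\gtrsim\varphi^s(A_v)$ for all words $v$. If $s\le2$ or $d\le3$, then $\cc^t(U)\gtrsim\hc^s(U)$ for all relatively open $U\subset K$. The constants do not depend on $v$ or $U$.
\end{lem}

\begin{proof}
Take a self-affine $\nu$ with $\dim\nu\ge s$, and $\varepsilon>0$ with $3\varepsilon<\min\{1,s-t\}$. Normalising the measures $\phi_v\nu_v$ of Corollary \ref{c:change}(1), we get tame probability measures $\lambda_v$ on $K_v$ with
\begin{equation}\label{e:lv}
\lambda_v(S)\lesssim r^{x-\varepsilon}/\varphi^x(A_v)\qquad(|S|\le r,\ \varepsilon\le x\le s).
\end{equation}
The case $x=s$ proves the first assertion.

By Frostman's lemma, there is a measure $m$, compactly supported in $U$, with $[m]_s\le1$ and $\|m\|\gtrsim\hc^s(U)$. Partition $K$ into cylinders $K_v$ with $\alpha_1(A_v)$ comparable to $\rho$. If $\rho$ is small, $m'=\sum m(K_v)\lambda_v$ is carried by $U$. It is tame, with ergodic measure $\bar\nu$. For $0<r\le1$, put
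\[p(v,v')=(\lambda_v\times\lambda_{v'})\{(z,z'):|z-z'|\le r\}.\]
We claim that, for each $v$,
\begin{equation}\label{e:pairs}
\sum_{v'}m(K_{v'})\,p(v,v')\lesssim r^{s-3\varepsilon}.
\end{equation}
Granting this, $\iint|z-z'|^{-t}\,dm'\,dm'\le C\|m\|$. The restriction of $m'$ to the points where its $t$-potential is at most $2C$ has mass at least $\|m\|/2$ and satisfies $[\,\cdot\,]_t\le2C$. This proves the lemma.

Only cylinders within distance $r$ of $K_v$ contribute to \eqref{e:pairs}, and their total mass is $O(\max\{r,\rho\}^s)$. This settles the case $r\ge\rho$. Together with \eqref{e:lv} it also settles the case $s\le1$. So assume $r<\rho$ and $s>1$, and let $x=\min\{s,2\}$.

Each $K_v$ lies within $O(\alpha_2(A_v))$ of a segment of length $O(\rho)$, which we call its axis. Let $\theta\in[0,\pi/2]$ be the angle between the axes of $K_v$ and $K_{v'}$, and put
\[b=\max\{r,\alpha_2(A_v),\alpha_2(A_{v'})\},\qquad D=\max\{b,\theta\rho\}.\]
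Then
\begin{equation}\label{e:two}
p(v,v')\lesssim\frac{r^{x-\varepsilon}}{\rho b^{x-1}}\cdot\frac{r^{-\varepsilon}b}{D}\le\frac{r^{x-2\varepsilon}}{\rho D^{x-1}}.
\end{equation}
To see this, suppose by symmetry that $\alpha_2(A_{v'})\ge\alpha_2(A_v)$. The first factor bounds the $\lambda_{v'}$-measure of an $r$-ball: use \eqref{e:lv} with exponent $1$ if $b=r$, and with exponent $x$ otherwise. The points of $K_v$ within $r$ of $K_{v'}$ lie within $O(b)$ of both axes, so they form a set of diameter $O(\rho b/D)$. The second factor bounds its $\lambda_v$-measure, by \eqref{e:lv} with exponent $1$.

There are $O(\log(2/r))$ dyadic ranges of $D$. The cylinders $K_{v'}$ in one range lie in a tube of length $O(\rho)$ and radius $O(D)$ about the axis of $K_v$. This tube has $m$-measure $O(\rho D^{s-1})$. With \eqref{e:two}, this proves \eqref{e:pairs} for $s\le2$.

Finally, let $d=3$ and $s>2$. The term $v'=v$ is $O(r^{s-\varepsilon})$ by \eqref{e:lv}, because $m(K_v)\lesssim\varphi^s(A_v)$ by \eqref{e:cover}. If $v'\ne v$ contributes, then by (S) the longest common prefix $w$ of $v$ and $v'$ has $\alpha_3(A_w)\lesssim r$. The cylinders of these prefixes are nested, so all such $K_{v'}$ lie in one slab of thickness $O(r)$. The intersection of the slab with the tube is covered by $O(\rho D/r^2)$ balls of radius $r$. Its $m$-measure is thus $O(\rho Dr^{s-2})$, and \eqref{e:two} with $x=2$ gives \eqref{e:pairs}.
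\end{proof}

\subsection{Proof of Theorem \ref{t:open}}
Note that $s\le s_*$, and that $\hc^t(U_n)$ is non-increasing in $t$. If $s<t\le d$, then \eqref{e:cover} gives
\[\sum_n\hc^t(T^{-n}U_n)\lesssim\sum_n\hc^t(U_n)\sum_{|w|=n}\varphi^t(A_w)<\infty.\]
So $\hdim W\le s$.

Now let $0<t<t'<s$. In each of the three cases, Lemma \ref{l:content} and \eqref{e:cover} give $\cc^t(U_n)\gtrsim\hc^{t'}(U_n)$. Since $P(t)>P(t')$, Lemma \ref{l:var} provides a self-affine measure $\nu$ with
\[h-\Phi(t)+\limsup_{n\to\infty}\tfrac1n\log\cc^t(U_n)>0.\]
Let $\cw_n$ consist of the words of length $n$ with $\varphi^t(A_w)\cc^t(U_n)\ge\nu(K_w)$. By \eqref{e:typical}, their total measure tends to one along a subsequence. Theorem \ref{t:MTP} gives $W\in\scg^t(K)$. As $t<s$ is arbitrary, $W\in\scg^s(K)$, and $\hdim W\ge s$ by Corollary \ref{c:dim}.

The last assertion follows from $\varphi^{t'}(A_v)\lesssim\hc^t(K_v)\lesssim\varphi^t(A_v)$, which holds for $0<t<t'<s_*$.\qed

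\section{Application to Euclidean balls}\label{s:balls}

\begin{proof}[Proof of Theorem \ref{t:balls}]
For $|w|=n$, put $r_w=\sup_{K_w}e^{-S_nf}$. The points of $K_w$ that hit the target at time $n$ lie in $\phi_w(B(y,r_w))$. By \eqref{e:cover}, this set has $t$-dimensional content $O(\varphi^t(A_w)r_w^t)$. For $t>s$ these numbers are summable over all words, so $\hdim W(y,f)\le s$.

Call $y$ \emph{$t$-thick} if, for every $\varepsilon>0$, there are arbitrarily small $r$ with
\[\cc^t(K\cap B(y,r))\ge r^{t+\varepsilon}.\]
We first show that $W(y,f)\in\scg^t(K)$ when $0<t<s$ and $y$ is $t$-thick. By Lemma \ref{l:var}, there are a self-affine measure $\nu$ and a number $\beta>\int f\,d\bar\nu$ with $h-\Phi(t)>t\beta$. Let $U_n=K\cap B(y,e^{-\beta n})$. Thickness gives $\limsup\frac1n\log\cc^t(U_n)\ge-t\beta$. Let $\cw_n$ consist of the words of length $n$ such that
\[\sup_{K_w}S_nf\le\beta n\qquad\text{and}\qquad\varphi^t(A_w)\,\cc^t(U_n)\ge\nu(K_w).\]
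The oscillation of $S_nf$ on cylinders of level $n$ is $o(n)$. So, by Birkhoff's theorem and \eqref{e:typical}, the total measure of these words tends to one along a subsequence. The $\limsup$ set in Theorem \ref{t:MTP} is contained in $W(y,f)$, which therefore lies in $\scg^t(K)$.

It remains to check that the centres in (1)--(3) are $t$-thick for every rational $t\in(0,s)$.

(1) Let $D=\dim\mu$ and $0<\varepsilon<D-t$. Almost every $y$ is a density point of some set $\Omega$ on which $\mu(\bar B(x,r))\le Cr^{D-\varepsilon}$ for all $r$. For small $r$, the tame measure $m=\mu|_{\Omega\cap B(y,r)}$ then satisfies
\[\|m\|\ge r^{D+\varepsilon},\qquad[m]_t\lesssim r^{D-\varepsilon-t}.\]
Hence $\cc^t(K\cap B(y,r))\gtrsim r^{t+2\varepsilon}$. Let $\varepsilon\to0$ along a sequence.

(2) Every ball $B(y,r)$ with $y\in K$ and $r\le1$ contains a cylinder $K_v$ with $\alpha_1(A_v)\gtrsim r$. For $t<t'<s\le1$, Lemma \ref{l:content} gives $\cc^t(K_v)\gtrsim r^{t'}$.

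(3) Let $t'\in(t,s)$ be rational. The set of $y\in K$ for which $\hc^{t'}(K\cap B(y,r))=o(r^{t'})$ is $\mathcal H^{t'}$-null. Indeed, it is a countable union of sets $N$, each having an $r_0\ge|N|$ such that $\hc^{t'}(K\cap B(y,2r))\le r^{t'}/2$ for $y\in N$ and $r\le r_0$. Applying this to the members of a cover of $N$ by its subsets gives $\hc^{t'}(N)\le\frac12\hc^{t'}(N)$. So, outside an $\mathcal H^s$-null set, for every such $t'$ we have $\hc^{t'}(K\cap B(y,r))\gtrsim r^{t'}$ along a sequence $r\to0$. By Lemma \ref{l:content}, these centres are $t$-thick.
\end{proof}

\end{document}
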